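\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\def\R{\mathbb{R}}
\def\d{\,\mathrm{d}}
\def\1{\mathbf{1}}
\def\Per{\mathrm{Per}}
\def\dist{\mathrm{dist}}
\def\Av{\mathbb{E}}
\def\cK{\mathcal{K}}
\def\cC{\mathcal{C}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{\bf On Singular Minimizers of Anisotropic Nonlocal Perimeters in Dimension Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\allowdisplaybreaks
\maketitle

\begin{abstract}
We study the regularity of minimizers of nonlocal perimeters whose kernel is
even, homogeneous, and smooth and positive away from the origin. In the plane,
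all entire minimizers are known to be flat. We show that this fails in
$\R^3$: for every sufficiently small order $s$, the cubic cone
$\{x_3(x_1^2+x_2^2-x_3^2)>0\}$ is a strict minimizer for a kernel of this type.
Thus three is the first dimension in which singular minimizing cones occur in
this class. The lowest dimension previously known was seven, and minimizers of
local anisotropic perimeters in $\R^3$ are smooth. The proof exploits the
mechanism of the limit formulas for $s$-perimeters as $s\to0^+$, which turns
long-range interactions into a volume term. We also obtain singular stable
cones in $\R^3$ for every $s\in(0,1)$.
\end{abstract}

\section{Introduction and main results}\label{sec-intro}

Fix $n\ge2$ and $s\in(0,1)$. We call a kernel on $\R^n$ \emph{admissible of
order $s$} if it has the form
\begin{equation}\label{kernel}
K(x)=a\Big(\frac{x}{|x|}\Big)\frac1{|x|^{n+s}},
\end{equation}
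where $a\in C^\infty(\mathbb S^{n-1})$ is even and strictly positive. The
interaction of two disjoint sets, and the $K$-perimeter of a set $F$ relative
to an open set $\Omega$, are
\begin{gather*}
L_K(A,B)=\int_A\int_BK(x-y)\d y\d x,\\
\Per_K(F,\Omega)=L_K(F\cap\Omega,F^c)+L_K(F\setminus\Omega,F^c\cap\Omega).
\end{gather*}
The choice $a\equiv1$ gives the $s$-perimeter $\Per_s$ of L.~Caffarelli,
J.-M.~Roquejoffre and O.~Savin \cite{CRS}. A central problem of the theory is
to find the first dimension in which a minimizing cone can be singular.

For $a\equiv1$, O.~Savin and E.~Valdinoci \cite{SV} proved that minimizing
cones in $\R^2$ are flat. The same holds for $n\le7$ when $s$ is close to $1$
\cite{CV}. In $\R^3$, even stable cones are flat if $s$ is close to $1$
\cite{CCS} or, by a recent theorem of R.~Tsiamis \cite{Ts}, close to $0$.
Singular minimizers were found only very recently. G.~Palatucci \cite{Pal}
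showed that one of the stable cones in $\R^7$ constructed by J.~D\'avila,
M.~del Pino and J.~Wei \cite{DPW} is minimizing for small $s$. The Simons cone
in $\R^8$ is minimizing for $s$ close to $1$ by \cite{NP}, and for all $s$ by
\cite{PW}.

For general kernels, E.~Cinti, J.~Serra and E.~Valdinoci \cite{CSV} proved that
half-planes are the only nontrivial stable sets, and hence the only nontrivial
minimizers, in $\R^2$. Their theorem covers every admissible kernel. Their
flatness results in $\R^3$ concern short-range kernels and leave the following
question open.
\begin{quote}
\emph{Is every nontrivial minimizing cone in $\R^3$ a half-space, for every
admissible kernel?}
\end{quote}
The local theory suggests a positive answer. Minimizers of smooth uniformly
elliptic anisotropic perimeters in $\R^3$ are smooth, by the theorem of
R.~Schoen, L.~Simon and F.~Almgren \cite{SSA}, and the first singular example,
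due to F.~Morgan \cite{Mor}, lies in $\R^4$. As far as we know, no singular
minimizer has been found for any admissible kernel in a dimension below seven.

We answer the question in the negative, using an idea from the asymptotics as
$s\to0^+$. In the spirit of the Maz'ya--Shaposhnikova formula \cite{MS}, one has
\begin{equation}\label{limit}
\lim_{s\to0^+}s\,\Per_s(F,\Omega)
=c_n\big[(1-\Xi_F)|F\cap\Omega|+\Xi_F|\Omega\setminus F|\big],
\end{equation}
provided that the perimeter is finite for some order and that the mass at
infinity $\Xi_F\in[0,1]$ exists. This was proved for regular domains by
S.~Dipierro, A.~Figalli, G.~Palatucci and E.~Valdinoci \cite{DFPV}. H.~Li and
B.~Wu \cite{LW} extended it to all bounded open sets and to the Dunkl setting.
Their argument splits the interaction in two. The short-range part disappears
after multiplication by $s$, and the long-range part sees only volume, however
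rough the sets are. We use this principle to \emph{design} a kernel. A
component of size $s$, concentrated near the horizontal directions, acts on a
cone as a bulk force, and this force keeps the sheets of the cone from merging.

\subsection{Main results}

We write points of $\R^3$ as $x=(x',z)\in\R^2\times\R$ and put $r=|x'|$.

\begin{definition}
A measurable set $F\subset\R^n$ \emph{minimizes} $\Per_K$ if, for every ball
$B$, we have $\Per_K(F,B)<\infty$ and $\Per_K(F,B)\le\Per_K(F',B)$ whenever
$F\triangle F'\subset B$.
\end{definition}

Our example is the cone
\begin{equation}\label{cone}
E=\big\{x\in\R^3:\ z(r^2-z^2)>0\big\}.
\end{equation}
Its boundary consists of the plane $\{z=0\}$ and the two nappes of $\{r=|z|\}$.
These three sheets meet only at the origin.

\begin{theorem}\label{main}
There is $s_0>0$ with the following property. For every $s\in(0,s_0)$ there is
an admissible kernel $K$ of order $s$ on $\R^3$, invariant under rotations
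about the $z$-axis, such that
\begin{equation}\label{main-ineq}
\Per_K(F,B)-\Per_K(E,B)\ge\frac14\int_{E\triangle F}
\frac{\dist(x,\partial E)}{|x|^{1+s}}\d x
\end{equation}
for every ball $B$ and every measurable $F$ with $E\triangle F\subset B$. In
particular, $E$ minimizes $\Per_K$, and it is the only minimizer with its
exterior datum, up to null sets.
\end{theorem}

\begin{corollary}\label{cor}
Let $s\in(0,s_0)$ and $n\ge2$. A nontrivial cone other than a half-space
minimizes $\Per_K$ for some admissible kernel $K$ of order $s$ on $\R^n$ if and
only if $n\ge3$. For $n\ge3$ one can take $E\times\R^{n-3}$, whose singular set
has dimension $n-3$.
\end{corollary}

\begin{remark}
(1) The theorem of \cite{SSA} therefore has no nonlocal analogue valid for all
orders. Moreover, the flatness theorem of \cite{Ts} does not extend to all
admissible kernels, even for minimizers.

(2) The kernel is $K=K_1+MK_2+\eta K_3$. The part $K_1$ lives on directions
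just outside $\{r\le|z|\}$. It makes the two nappes very stiff, but it also
pulls them towards the plane. The part $MK_2$, with $M$ of order $s$, lives on
almost horizontal directions. Along these directions the mass at infinity of
$E$ is $1$ above the plane and $0$ below it. This dependence on the base point,
which is absent in \cite[Lemma 4.2]{LW}, produces a bulk force proportional to
$\operatorname{sign}z$. The force cancels the pull on the nappes and pins the
plane. The last part is isotropic and makes $K$ positive. The mass at infinity
was used as a forcing term in \cite{BLV}, in the study of stickiness.

(3) The ratio $\max a/\min a$ in our construction tends to infinity as
$s\to0^+$. We make no claim about kernels that are negative powers of a norm,
as in \cite{Lud}, nor about minimizers when $s\ge s_0$.
\end{remark}

For stable cones, the restriction on $s$ can be removed. Let $F$ be a cone for
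which $\Sigma=\partial F\setminus\{0\}$ is smooth, with outer normal $\nu$. We
call $F$ \emph{stationary} if
$\mathrm{p.v.}\int(\1_{F^c}-\1_F)(y)K(x-y)\d y=0$ on $\Sigma$. We call it
\emph{stable} if, in addition, every $f\in C_c^\infty(\Sigma)$ satisfies
\begin{equation}\label{stable}
\iint_{\Sigma\times\Sigma}|\nu(x)-\nu(y)|^2f(x)^2K(x-y)
\le\iint_{\Sigma\times\Sigma}|f(x)-f(y)|^2K(x-y).
\end{equation}

\begin{proposition}\label{prop-stable}
For every $s\in(0,1)$, the cone $\{r<|z|\}\subset\R^3$ is stable for some
admissible kernel of order $s$.
\end{proposition}

\subsection{Structure of the paper}

Section \ref{sec-pre} reduces Theorem \ref{main} to a one-sided inequality and
provides the tools that separate the three sheets. Section \ref{sec-kernels}
analyzes $K_2$ and $K_1$ for small $s$; its two propositions are the core of
the argument. Theorem \ref{main} and Corollary \ref{cor} are proved in Section
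\ref{sec-proof}, and Proposition \ref{prop-stable} in Appendix \ref{app}.

\subsection{Notation}

\begin{itemize}
\item Sets are measurable, and null sets are ignored. We put
\begin{gather*}
\Pi=\{z>0\},\quad \Gamma=\{r<z\},\quad \Gamma^-=-\Gamma,\quad W=\{0<z<r\},\\
Z=\Gamma^-\cup\{z<r<3z\},\qquad S=\{0<2z<r\}.
\end{gather*}
Thus $E=\Gamma^-\cup W=Z\cup S$ and $E^c=-E$.
\item $d(x)=\big|r-|z|\big|$ and $Q(A)=\int_A d(x)|z|^{-1-s}\d x$. When several
points are involved, we write $r_x,z_x$ for the coordinates of $x$.
\item $e_\phi=(\cos\phi,\sin\phi)$ and $e=(e_0,1)\in\partial\Gamma$. The symbol
$\Av$ denotes the average over $\phi\in[-\pi,\pi]$.
\item $f\preceq g$ means $f\le Cg$ with an absolute constant $C$. Dependence on
a parameter is shown by a subscript, as in $\preceq_\kappa$ or $C_s$.
\end{itemize}

\section{Preparations}\label{sec-pre}

The definitions and identities of Section \ref{sec-prelim} hold for all
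$s\in(0,1)$. From Section \ref{sec-tools} to the end of Section
\ref{sec-proof}, we assume $s\le1/4$.

\subsection{Preliminaries on kernels and excess}\label{sec-prelim}

Let $\cK$ be the set of kernels \eqref{kernel} on $\R^3$ for which $a$ is
smooth, even, nonnegative and invariant under rotations about the $z$-axis.
Such kernels are also even in $z$. We put $m(K)=\int_{\mathbb S^2}a$,
$\|K\|=\max a$ and $U_G(x)=\int_GK(x-y)\d y$. We disintegrate $K$ along lines:
\begin{equation}\label{lines}
\int fK\d x=\frac12\int\!\!\int_\R f(t\theta)\frac{\d t}{|t|^{1+s}}\d\mu(\theta).
\end{equation}
One can take $\mu=a\d\theta$ on $\mathbb S^2$, but we also allow vectors
$\theta$ of other lengths. In all cases $m(K)=\int|\theta|^s\d\mu$.

Let $\ell(\theta)\in[0,\infty]$ be the length of $\{t:e+t\theta\in\Gamma\}$.
Define
\[
h(K)=\frac1s\int\ell^{-s}\d\mu,\qquad
u(K)=2U_{\Pi^c}(e)=\frac1s\int|\theta_3|^s\d\mu,\qquad
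v(K)=2U_{\Gamma^-}(e),
\]
and $b(K)=h(K)-u(K)+v(K)$. These numbers are finite and linear in $K$. Indeed,
$h$ is the nonlocal mean curvature of $\Gamma$ at the smooth point $e$, and $b$
is that of $E^c$.

We now introduce three kernels in $\cK$. Fix nonnegative functions
$\psi\in C_c^\infty((1,2))$ and $\chi\in C_c^\infty((-1,1))$ of integral $1$,
with $\chi$ even and nonincreasing on $[0,1)$. For
$\varepsilon,\delta\in(0,1/100]$, set
\begin{equation}\label{three}
K_1=\frac{|z|^{-3-s}}{2\pi\varepsilon}\,
\psi\Big(\frac{r^2-z^2}{\varepsilon z^2}\Big),\qquad
K_2=\frac{r^{-3-s}}{\delta}\,\chi\Big(\frac z{\delta r}\Big),\qquad
K_3=|x|^{-3-s}.
\end{equation}
A change of variables shows that \eqref{lines} holds with
\begin{align}
\theta&=(\rho e_\phi,1),\quad\rho=\sqrt{1+\sigma},&
\mathrm d\mu&=\psi\Big(\frac\sigma\varepsilon\Big)
\frac{\mathrm d\sigma}{\varepsilon}\frac{\mathrm d\phi}{2\pi}
&&\text{for }K_1,\label{mu1}\\
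\theta&=(e_\phi,\delta\xi),&\mathrm d\mu&=\chi(\xi)\d\xi\d\phi
&&\text{for }K_2.\label{mu2}
\end{align}
Hence $m(K_1)\le2$ and $m(K_2)\le7$. Moreover $\|K_1\|\preceq1/\varepsilon$ and
$\|K_2\|\preceq1/\delta$, and both $K_1$ and $K_2$ vanish on $\Gamma$.

For a bounded set $A\subset G$, the cost of removing $A$ from $G$ is the
\emph{excess}
\[
D_G(A)=L_K(A,G\setminus A)-L_K(A,G^c)\in(-\infty,\infty].
\]
All sets $G$ below are bounded by planes and circular cones. The function
$\dist(\cdot,\partial G)^{-s}$ is then locally integrable, so
$L_K(A,G^c)<\infty$. For the same reason, every interaction that is subtracted
below is finite.

\begin{lemma}\label{reduction}
Inequality \eqref{main-ineq} holds provided that
\begin{equation}\label{one-sided}
D_E(A)\ge\frac14\int_A\frac{\dist(x,\partial E)}{|x|^{1+s}}\d x
\quad\text{for every bounded }A\subset E.
\end{equation}
\end{lemma}
\begin{proof}
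Let $A=E\setminus F$ and $A'=F\setminus E$. Expanding both perimeters gives
\[
\Per_K(F,B)-\Per_K(E,B)=D_E(A)+D_{E^c}(A')+2L_K(A,A').
\]
Since $E^c=-E$ and $K$ is even, $D_{E^c}(A')=D_E(-A')$.
\end{proof}

Put $V_K=2U_\Gamma-2U_{\Gamma^-}$. Comparing $E$ with each of its sheets gives
\begin{align}
D_E(A)&=D_{\Gamma^-}(A)+\int_A\big(u|z|^{-s}-2U_\Gamma\big),
&&A\subset\Gamma^-,\label{id1}\\
D_E(A)&=D_{\Gamma^c}(A)-\int_A\big(uz^{-s}-2U_{\Gamma^-}\big)
=D_\Pi(A)-\int_AV_K,&&A\subset W.\label{id2}
\end{align}
From now on, $A_1\subset\Gamma^-$ and $A_2\subset\{z<r<3z\}$ denote bounded
sets. We measure their joint excess, with the first variation removed, by
\begin{equation}\label{defC}
\begin{split}
\cC_K(A_1,A_2)={}&D_E(A_1)+D_E(A_2)-2L_K(A_1,A_2)\\
&+b(K)\Big(\int_{A_1}|z|^{-s}-\int_{A_2}z^{-s}\Big).
\end{split}
\end{equation}
This is linear in $K$. By \eqref{id1} and \eqref{id2},
$\cC_K={\rm I}_1+{\rm I}_2+{\rm I}_3$, where
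\begin{gather*}
{\rm I}_1=D_{\Gamma^-}(A_1)+h\int_{A_1}|z|^{-s},\qquad
{\rm I}_2=D_{\Gamma^c}(A_2)-h\int_{A_2}z^{-s},\\
{\rm I}_3=\int_{A_1}\big(v|z|^{-s}-2U_\Gamma\big)
+\int_{A_2}\big(2U_{\Gamma^-}-vz^{-s}\big)-2L_K(A_1,A_2).
\end{gather*}
If $K$ vanishes on $\Gamma$, then $v=0$ and $U_\Gamma=0$ on $\Gamma^-$. Since
$L_K(A_1,A_2)\le\int_{A_2}U_{\Gamma^-}$, we get
\begin{equation}\label{I3}
{\rm I}_3\ge0\quad\text{for }K=K_1\text{ and for }K=K_2.
\end{equation}

\subsection{Calibration and decoupling tools}\label{sec-tools}

The first lemma is a version of the nonlocal calibration argument of
X.~Cabr\'e \cite{Cab} and V.~Pagliari \cite{Pag}.

\begin{lemma}\label{calib}
Let $K\in\cK$. Let $\Lambda:\R^3\to(-\infty,\infty]$ be measurable, with
$|\{\Lambda=t\}|=0$ for all $t\in\R$, and put $G=\{\Lambda<0\}$. Assume that
for a.e.\ $x\in\{\Lambda<\infty\}$ and $\mu$-a.e.\ $\theta$, the set
$\{t:\Lambda(x+t\theta)<\Lambda(x)\}$ is an interval with endpoint $0$. Let
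$\ell(x,\theta)$ be its length, and put
$H(x)=s^{-1}\int\ell(x,\theta)^{-s}\d\mu$. Then, for bounded $A$,
\[
D_G(A)\ge-\int_AH\quad\text{if }A\subset G,\qquad
D_{G^c}(A)\ge\int_AH\quad\text{if }A\subset\{0<\Lambda<\infty\}.
\]
\end{lemma}
\begin{proof}
For $\gamma>0$ let $K^\gamma=K\1_{\{|x|>\gamma\}}$. By \eqref{lines},
\[
H^\gamma(x):=\int\operatorname{sign}\big(\Lambda(y)-\Lambda(x)\big)
K^\gamma(x-y)\d y=\frac1s\int\max\{\ell(x,\theta),\gamma\}^{-s}\d\mu .
\]
Integrate over $x\in A$. The contribution of $y\in A$ vanishes by antisymmetry.
If $A\subset G$, the sign equals $1$ for $y\in G^c$, so
\[
\int_AH^\gamma\ge L_{K^\gamma}(A,G^c)-L_{K^\gamma}(A,G\setminus A).
\]
If $A\subset G^c$, it equals $-1$ for $y\in G$, so
\[
\int_AH^\gamma\le L_{K^\gamma}(A,G^c\setminus A)-L_{K^\gamma}(A,G).
\]
Each term converges monotonically as $\gamma\to0^+$.
\end{proof}

The choice $\Lambda=-z$ gives
\begin{equation}\label{half}
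D_\Pi(A)\ge0\quad\text{for all }K\in\cK\text{ and all bounded }A\subset\Pi.
\end{equation}
Translates of $\Gamma$ give the next lemma. It is a quantitative form of the
principle behind \eqref{limit}: the excess is bounded below by a volume term,
with a relative error of order $s$.

\begin{lemma}\label{translates}
For every $K\in\cK$ and $i=1,2$, we have ${\rm I}_i\ge-24\,s\,h(K)\,Q(A_i)$.
\end{lemma}
\begin{proof}
For ${\rm I}_2$, take $\Lambda=r-z$. By homogeneity, $H=hr^{-s}$. On $A_2$ we
have $r^{-s}\ge z^{-s}(1-sd/z)$, which gives the claim.

For ${\rm I}_1$, we reflect and work in $\Gamma$. Given $p\in\R^2$ with
$|p|\le1/2$, let $\Lambda(x)=-t$, where $t$ is defined by
$x\in\partial\Gamma+t(p,1)$. Then $H=h\zeta^{-s}$, with $\zeta=z-t=|x'-tp|$.
For $x\in\Gamma$ we have $t>0$, and the triangle inequality gives
\[
\zeta\ge z-2d,\qquad \zeta\ge\tfrac23|x'-zp|.
\]
If $d\le z/4$, the first bound gives $z/\zeta\le1+4d/z$. The second shows that
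the mean of $z/\zeta$ over the disc $\{|p|\le1/2\}$ is at most $6$. So this
mean is always at most $1+24d/z$. Now use $(z/\zeta)^s\le1+s(z/\zeta-1)$, and
average the conclusion of Lemma \ref{calib} over $p$.
\end{proof}

Given a bounded set $A\subset E$ and $\tau\in(2,3)$, we split $A$ into
\begin{equation}\label{split}
A_1=A\cap\Gamma^-,\qquad A_2^\tau=A\cap\{z<r<\tau z\},\qquad
A_3^\tau=A\cap\{0<\tau z<r\}.
\end{equation}
The following lemma decouples the piece near the plane from the other two.

\begin{lemma}\label{decouple}
Let $\kappa\in(0,1/100]$. For $K\in\cK$ there is a function $w_K\ge0$ on $S$,
linear in $K$, such that for every bounded $A\subset E$,
\begin{equation}\label{dec}
\int_2^3L_K(A_1\cup A_2^\tau,A_3^\tau)\d\tau
\le C_0\kappa^{2/3}m(K)\,Q(A\cap Z)+\int_{A\cap S}w_K,
\end{equation}
where $C_0$ is an absolute constant. Moreover,
\[
{\rm(i)}\ w_K\preceq_\kappa\frac{m(K)}{r^{s}},\qquad
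{\rm(ii)}\ w_K\preceq_\kappa\|K\|\frac{z}{r^{1+s}},\qquad
{\rm(iii)}\ w_{K_2}\preceq_\kappa\frac{z}{r^{1+s}}.
\]
\end{lemma}
\begin{proof}
Define $\omega=\max\{2,\min\{r/z,3\}\}$ on $W$ and $\omega=2$ on $\Gamma^-$.
The left-hand side of \eqref{dec} equals
$\int_{A\cap Z}\int_{A\cap S}P(x,y)K(x-y)\d y\d x$, where
$P=(\omega(y)-\omega(x))_+$. Since $\omega$ is homogeneous of degree $0$ and
Lipschitz on $E\cap\mathbb S^2$, we have $P\le1$ and $P\preceq|x-y|/|y|$. For
$t>0$ and $y\in S$, set
\[
X(t)=\{x\in Z:\ d(x)|x|^{1/2}<t\},\qquad
w_K(y)=\int_{X(z_y|y|^{1/2}/\kappa)}P(x,y)K(x-y)\d x .
\]
The function $w_K$ is homogeneous of degree $-s$.

\textsc{Step I}. We prove \eqref{dec}. By homogeneity, it suffices to show that
for $x\in Z$ with $|x|=1$,
\begin{equation}\label{xweight}
\int_{\{y\in S:\ z_y|y|^{1/2}\le\kappa d(x)\}}K(x-y)\d y
\preceq\kappa^{2/3}m(K)\,d(x).
\end{equation}
Here $|z_x|\ge1/4$ and $d(x)\le1$. Let $y=x+t\theta$, with $|\theta|=1$, belong
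to the domain of integration. As $|y|\ge z_y$ and $|y|\ge|x\times\theta|$, we
have
\[
0<z_y\le J(\theta):=\min\big\{\kappa^{2/3},\
\kappa d(x)|x\times\theta|^{-1/2}\big\}\le\tfrac18 .
\]
Thus $|t\theta_3|\ge1/8$, and $|t|^{-1-s}\preceq|\theta_3|$. Taking $z_y$ as
the variable on each line, we bound the left-hand side of \eqref{xweight} by
$C\int aJ\d\theta$.

If $r_x<|z_x|/2$, then $d(x)\ge1/8$, and the bound $J\le\kappa^{2/3}$ suffices.
If $r_x\ge|z_x|/2$, then $|\sin\phi|\preceq|x\times\theta|$, where $\phi$ is
the angle between $x'$ and $\theta'$. Indeed, $|x\times\theta|$ is at least
$r_x|\theta'||\sin\phi|$, and also at least $r_x|\theta_3|-|\theta'|$. Since
$a$ does not depend on $\phi$ and $\Av|\sin\phi|^{-1/2}<\infty$, we obtain
\eqref{xweight}.

\textsc{Step II}. We prove (i). Let $|y|=1$, and write $x=y+t\theta$ with
$|\theta|=1$. Let $t_\kappa$ be a large constant depending only on $\kappa$.
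The range $|t|\le t_\kappa$ contributes at most $C_\kappa m(K)$, because
$P\preceq|t|$. Suppose that $|t|>t_\kappa$ and $x\in X(1/\kappa)$. Then
$d(x)\le1$, so $r_x\ge|x|/2$ and $|\theta'|\ge1/4$. If $\phi$ is the angle
between $y'$ and $\theta'$, then
\[
\big|r_y^2+t^2|\theta'|^2+2tr_y|\theta'|\cos\phi-(z_y+t\theta_3)^2\big|
=|r_x^2-z_x^2|\preceq_\kappa|t|^{1/2}.
\]
For fixed $t$ and $\theta_3$, this confines $\cos\phi$ to an interval of length
$C_\kappa|t|^{-1/2}$, and hence $\phi$ to a set of measure
$C_\kappa|t|^{-1/4}$. Since $|t|^{-5/4}$ is integrable at infinity, (i)
follows.

\textsc{Step III}. We prove (ii) and (iii), again for $|y|=1$. If $z_y\ge1/10$,
both follow from (i). Otherwise $1+|x|\preceq|x-y|$ for $x\in Z$. The
horizontal slice of $X(t)$ at height $\zeta$ has area at most
$Ct|\zeta|^{1/2}$. Therefore
\begin{equation}\label{Xt}
\int_{X(t)}(1+|x|)^{-3}\d x\preceq t,
\end{equation}
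which gives (ii). For (iii), note that for $y\in S$ with $|y|=1$,
\begin{equation}\label{reach}
r_x<3|z_x|\ \text{ and }\ K_2(x-y)\ne0
\quad\Longrightarrow\quad|z_x|\le1\ \text{ and }\ |z_x-z_y|\le4\delta,
\end{equation}
because $|z_x-z_y|\le\delta(1+3|z_x|)$. So only an interval of heights of
length $8\delta$ contributes. There the slices have area at most
$Cz_y/\kappa$, and $K_2(x-y)\preceq1/\delta$.
\end{proof}

\begin{lemma}\label{crude}
{\rm(i)} On $S$ we have $V_K\preceq\|K\|zr^{-1-s}$ for all $K\in\cK$, and
$V_{K_2}\preceq zr^{-1-s}$.

{\rm(ii)} $\cC_{K_3}(A_1,A_2)\ge-C_sQ(A_1\cup A_2)$.
\end{lemma}
\begin{proof}
(i) Let $y\in S$ with $|y|=1$. By reflection,
$U_{\Gamma^-}(y)=U_\Gamma(y',-z_y)$. Hence
\[
V_K(y)=2\int_{\Gamma\setminus(\Gamma+(0,0,2z_y))}K(x-y)\d x.
\]
The slice of this domain at height $\zeta$ has area at most $4\pi\zeta z_y$,
and $1+|x|\preceq|x-y|$ on $\Gamma$. This gives the first bound. The second
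follows from \eqref{reach} as above.

(ii) Lemma \ref{translates} handles ${\rm I}_1$ and ${\rm I}_2$. The function
$U_{\Gamma^-}$ is smooth and homogeneous in $\Pi$, so
$|2U_{\Gamma^-}-vz^{-s}|\le C_sdz^{-1-s}$ on $\{r<3z\}$. By reflection, this
handles both integrals in ${\rm I}_3$.

To bound $L_{K_3}(A_1,A_2)$, assign each pair of points to the one at which
$d(x)|x|^{1/2}$ is larger. If this point $x$ has $|x|=1$, then its partners $y$
lie in $X(d(x))$ and satisfy $1+|y|\preceq|x-y|$. By \eqref{Xt} and
homogeneity, $L_{K_3}(A_1,A_2)\preceq Q(A_1\cup A_2)$.
\end{proof}

\section{The two concentrated kernels as $s\to0^+$}\label{sec-kernels}

We start with $K_2$. The first proposition says that $sK_2$ acts as a volume
term of strength close to $2\pi$, with an error $O(s)$ near the nappes.

\begin{proposition}\label{prop-K2}
There is $s_1>0$ such that for every $s\le s_1$ there are $\delta_0,\xi_0>0$,
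depending only on $s$, with the following property. If $\delta\le\delta_0$ and
$K=K_2$, then:
\begin{itemize}
\item[\rm(a)] $6\le s\,b(K_2)\le s\,h(K_2)\le6.5$;
\item[\rm(b)] $\cC_{K_2}(A_1,A_2)\ge-156\,Q(A_1\cup A_2)$;
\item[\rm(c)] for every bounded $A\subset\Pi$,
\[
D_\Pi(A)\ge\frac6s\int_A\min\Big\{1,\frac{z}{\delta\xi_0r}\Big\}\frac{\d x}{r^{s}}.
\]
\end{itemize}
\end{proposition}
\begin{proof}
In the representation \eqref{mu2},
$\ell(\theta)=2|\cos\phi-\delta\xi|/(1-\delta^2\xi^2)$. Hence
$s\,h(K_2)\to2\pi$ as $s\to0^+$, uniformly in $\delta$. Also $v(K_2)=0$, and
$s\,u(K_2)\le2\pi\delta^s\to0$ as $\delta\to0^+$ with $s$ fixed. This proves
(a). Part (b) follows from (a), \eqref{I3} and Lemma \ref{translates}.

For (c), we calibrate with $\Lambda=zr^{1/2}$ and use the symmetric truncation
\[
K^\gamma(x,y)=K_2(x-y)\1_{\{|x'-y'|^2>\gamma r_xr_y\}}.
\]
Its integral in $y$ is at most $C_{\gamma,s}r_x^{-s}$, which is locally
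integrable. As in Lemma \ref{calib}, the truncated excess of $A$ in $\Pi$ is at
least $\int_Ag^\gamma$, where
\[
g^\gamma(x)=\int\operatorname{sign}\big(\Lambda(y)-\Lambda(x)\big)
K^\gamma(x,y)\d y.
\]
The function $g^\gamma$ is homogeneous of degree $-s$, so let
$x=(e_0,\delta\xi)$ with $\xi>0$. Put $\Psi(t)=\int_{-t}^t\chi$. This function
is odd, concave on $[0,\infty)$, and equal to $1$ on $[1,\infty)$. Integration
in $z_y$ gives
\[
g^\gamma(x)=\int_{O_\gamma}\frac{\Psi(\xi k(p))}{|p-e_0|^{2+s}}\d p,\qquad
k(p)=\frac{1-|p|^{-1/2}}{|p-e_0|},
\]
where $O_\gamma=\{p\in\R^2:|p-e_0|^2>\gamma|p|\}$.

We now use the inversion $p\mapsto p/|p|^2$, as in the proof of the fractional
Hardy inequality in \cite{FS}. It preserves $O_\gamma$, it changes $k(p)$ into
$-|p|^{3/2}k(p)$, and it multiplies $|p-e_0|^{-2-s}\d p$ by $|p|^{s-2}$. For
$|p|>1$, concavity gives $\Psi(|p|^{3/2}\xi k)\le|p|^{3/2}\Psi(\xi k)$.
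Therefore
\[
g^\gamma(x)\ge\int_{O_\gamma\cap\{|p|>1\}}
\Psi(\xi k(p))\,\frac{1-|p|^{s-1/2}}{|p-e_0|^{2+s}}\d p .
\]
As $\gamma\to0^+$, the right-hand side increases to a function $\mathcal G(\xi)$
that does not depend on $\delta$. Thus
$D_\Pi(A)\ge\int_A\mathcal G(z/(\delta r))\,r^{-s}\d x$.

The function $\mathcal G$ is concave and nondecreasing, $\mathcal G(0)=0$, and
\[
\mathcal G(\infty)=\int_{|p|>1}\frac{1-|p|^{s-1/2}}{|p-e_0|^{2+s}}\d p
=\frac{2\pi}s+O(1).
\]
Here the short-range part $\{|p|\le2\}$ is bounded uniformly in $s$, and the
term $2\pi/s$ comes from the tail. For small $s$ we can therefore choose
$\xi_0$ with $\mathcal G(\xi_0)\ge6/s$. Then
$\mathcal G(\xi)\ge(6/s)\min\{1,\xi/\xi_0\}$.
\end{proof}

The second proposition expresses the stiffness produced by $K_1$. It also shows
that near the plane the pull of $K_1$ is weaker, by a fixed factor, than on the
nappes.

\begin{proposition}\label{prop-K1}
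For every $N\ge1$ there is $\varepsilon_0>0$, and for every
$\varepsilon\le\varepsilon_0$ there is $s_2>0$, such that for $s\le s_2$:
\begin{itemize}
\item[\rm(a)] the number $T=-b(K_1)$ satisfies $|T-\log(1/\varepsilon)|\le1$;
\item[\rm(b)] $\cC_{K_1}(A_1,A_2)\ge\frac12Q(A_1)+NQ(A_2)$;
\item[\rm(c)] $V_{K_1}\le0.7\,T\min\{1,z/(\varepsilon r)\}\,r^{-s}$ on $S$.
\end{itemize}
\end{proposition}

The proof rests on two lemmas about the calibration
\begin{equation}\label{leaves}
\Lambda=\frac{r^2-z^2}{\sqrt z}\quad\text{in }\Pi,\qquad
\Lambda=\infty\quad\text{in }\Pi^c,
\end{equation}
for which $\{\Lambda<0\}=\Gamma$. We first compute its chords. Let
$x=(re_0,1)$, $\lambda=\Lambda(x)=r^2-1$, and $\theta=(\rho e_\phi,1)$ with
$\rho^2=1+\sigma$. Put
\[
c=r^2+\rho^2-2r\rho\cos\phi,\qquad
g(t)=\sigma t+\lambda\frac{\sqrt t}{1+\sqrt t}.
\]
At the point $y=x+(t-1)\theta$, which has height $t>0$, one finds
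$r_y^2-t^2=(t-1)(\sigma t-c)+\lambda t$. Hence
\[
\sqrt t\,\big(\Lambda(y)-\lambda\big)=(t-1)\big(g(t)-c\big).
\]
We have $g(0)=0$ and $g(\infty)=\infty$. The function $g$ is increasing if
$\lambda\ge0$. If $\lambda<0$, it is convex, and $c\ge(\rho-1)^2>0$. So the
equation $g(t_*)=c$ has a unique solution $t_*\ge0$, and $g(t)-c$ has the sign
of $t-t_*$. The hypothesis of Lemma \ref{calib} therefore holds for $K_1$, with
$\ell=|t_*-1|$. Computing $g(t_*)-g(1)$, we obtain
\begin{equation}\label{chord}
\ell=\frac{|B|}{\sigma Y},\qquad
B=2+\frac\lambda2-2r\rho\cos\phi,\qquad
Y=1+\frac{\lambda}{2\sigma(1+\sqrt{t_*})^2}.
\end{equation}
Here $B=c-g(1)$, and $\sigma Y$ is the difference quotient of $g$ between $1$
and $t_*$. It is positive; if $t_*=1$ and $\lambda<0$, this follows from
$g'(1)\ge c$. The functions $t_*$ and $Y$ are continuous in
$(\lambda,\phi,\sigma)$. For $\lambda\in[-1,8]$, that is, for $r\le3$, define
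\[
\Phi_s(\lambda)=\Av\,\frac{\ell^{-s}-1}{s},\qquad
\Phi_0(\lambda)=-\Av\log\ell .
\]

\begin{lemma}\label{order0}
We have $\Phi_0(0)=\log(\sigma/\rho)$. Given $N\ge1$, for all sufficiently
small $\sigma$,
\[
\Phi_0(\lambda)-\Phi_0(0)\le-\tfrac35|\lambda|\quad\text{on }[-1,0],\qquad
\Phi_0(\lambda)-\Phi_0(0)\ge2N\lambda\quad\text{on }[0,8].
\]
\end{lemma}
\begin{proof}
We use the classical formula
\[
\Av\log|\alpha-\beta\cos\phi|=
\begin{cases}\log(\beta/2),&0<\alpha\le\beta,\\
\log\big((\alpha+\sqrt{\alpha^2-\beta^2})/2\big),&0\le\beta<\alpha.\end{cases}
\]
It gives $\Av\log|B|\ge\log(r\rho)$. Equality holds for $\lambda\in[0,8]$,
since then $2+\lambda/2\le2r$. Hence $\Phi_0(0)=\log(\sigma/\rho)$, and
\begin{equation}\label{diff}
\Phi_0(\lambda)-\Phi_0(0)\le\Av\log Y-\log r,
\quad\text{with equality for }\lambda\in[0,8].
\end{equation}
Note that $\log Y$ has the sign of $\lambda$ for every $\phi$.

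\textsc{Step I}. Let $|\lambda|\le1/2$, so that $|\log r|\le|\lambda|$. If
$|\phi|\le\sqrt{\sigma+|\lambda|}$, then
\[
\sigma t_*\le c+|\lambda|=(r-\rho)^2+2r\rho(1-\cos\phi)+|\lambda|
\preceq\sigma+|\lambda|.
\]
For these $\phi$ we get $|\lambda|/(\sigma+|\lambda|)\preceq|Y-1|$. Moreover
$|\log Y|\ge\log(1+|Y-1|)$. So \eqref{diff} yields, with an absolute constant
$c_1>0$,
\[
\operatorname{sign}(\lambda)\big(\Phi_0(\lambda)-\Phi_0(0)\big)
\ge|\lambda|\Big(\frac{c_1}{\sqrt{\sigma+|\lambda|}}-1\Big).
\]
Choose $\lambda_0\in(0,1/2]$ with $c_1/\sqrt{2\lambda_0}\ge2N+1$. Then both
claims hold when $|\lambda|\le\lambda_0$ and $\sigma\le\lambda_0$.

\textsc{Step II}. Let $\lambda\in[-1,-\lambda_0]$. Then
$c\ge(1-r)^2\ge\lambda_0^2/4$, so $t_*\ge c/\sigma\to\infty$ as $\sigma\to0^+$.
The equation $g(t_*)=c$ gives
\[
\sigma\ell=c+|\lambda|\frac{\sqrt{t_*}}{1+\sqrt{t_*}}-\sigma
\longrightarrow2-2r\cos\phi\ge\lambda_0,
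\]
uniformly in $\lambda$ and $\phi$. Therefore $\Phi_0(\lambda)-\Phi_0(0)$
converges uniformly to $-\log(1+\sqrt{|\lambda|})$, which is at most
$-|\lambda|\log2$. Since $\log2>3/5$, the first claim follows.

\textsc{Step III}. Let $\lambda\in[\lambda_0,8]$. Then $(r-1)^2\le\lambda/2$.
Hence there is $\phi_0>0$, depending only on $\lambda_0$, such that
$c\le3\lambda/4$ for $|\phi|\le\phi_0$ and all small $\sigma$. For these
$\phi$, the equation $g(t_*)=c$ forces $\sqrt{t_*}\le3$. By \eqref{diff},
\[
\Phi_0(\lambda)-\Phi_0(0)\ge
\frac{\phi_0}{\pi}\log\Big(1+\frac{\lambda_0}{32\sigma}\Big)-\log3,
\]
which exceeds $16N$ for small $\sigma$.
\end{proof}

\begin{lemma}\label{converge}
Fix $\varepsilon$. As $s\to0^+$, we have $\Phi_s(0)\to\Phi_0(0)$ and
\[
\frac{\Phi_s(\lambda)-\Phi_s(0)}{\lambda}\longrightarrow
\frac{\Phi_0(\lambda)-\Phi_0(0)}{\lambda},
\]
uniformly in $\lambda\in[-1,8]\setminus\{0\}$ and
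$\sigma\in[\varepsilon,2\varepsilon]$.
\end{lemma}
\begin{proof}
Let $f_s(t)=(|t|^{-s}-1)/s$ and $f_0(t)=-\log|t|$, and put
$J_s(\lambda)=\Av f_s(B)$. We have $|B|\le20$, and
$|f_s(t)-f_0(t)|\preceq s|t|^{-1/3}$ for $|t|\le20$. Since
$2+\lambda/2\ge3/2$, we also have $\Av|B|^{-1/3}\preceq1$. Thus $J_s\to J_0$
uniformly, and $\Av\big||B|^{-s}-1\big|\preceq s$. This gives the first
assertion.

For the second, \eqref{chord} yields
\[
\Phi_s(\lambda)-\Phi_s(0)=\sigma^s\,\Av\Big[|B|^{-s}\frac{Y^s-1}{s}\Big]
+\sigma^s\big(J_s(\lambda)-J_s(0)\big).
\]
By compactness, $Y$ is bounded above and away from $0$. Also
$|Y-1|\le|\lambda|/(2\varepsilon)$. Hence $|\log Y|\le C_\varepsilon|\lambda|$,
and the first term equals $\Av\log Y+O_\varepsilon(s|\lambda|)$.

It remains to show that $J_s\to J_0$ in $C^1$ near $\lambda=0$. Since $\rho>1$,
for small $|\lambda|$ the function $\phi\mapsto B$ has exactly two zeros, and
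both are simple. Take a smooth partition of unity in $\phi$, and use $B$ as the
variable near each zero. Then $J_s$ is a sum of integrals
$\int f_s(t)k(t,\lambda,\sigma)\d t$, with $k$ smooth and compactly supported
in $t$, and of an integral on which $|B|$ is bounded below. All of these
converge together with their $\lambda$-derivatives, locally uniformly in
$\sigma$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-K1}]
Denote by a bar the average over $\sigma$ with respect to
$\psi(\sigma/\varepsilon)\d\sigma/\varepsilon$. By \eqref{mu1}, $u(K_1)=1/s$,
so $b(K_1)=\overline{\Phi_s}(0)$. Lemmas \ref{order0} and \ref{converge} give
(a), because $\log2<1$.

For the calibration \eqref{leaves} we have
\[
H(x)-hz^{-s}=z^{-s}\big(\overline{\Phi_s}(\lambda)-\overline{\Phi_s}(0)\big),
\qquad\lambda=\frac{r^2}{z^2}-1,\qquad|\lambda|\ge\frac dz .
\]
By the same two lemmas, for small $s$ this is at most $-\frac12dz^{-1-s}$ in
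$\Gamma$, and at least $Ndz^{-1-s}$ in $\{z<r<3z\}$. Lemma \ref{calib} gives
${\rm I}_1\ge\frac12Q(A_1)$ and ${\rm I}_2\ge NQ(A_2)$. With \eqref{I3}, this
proves (b).

For (c), let $y=(e_0,z)$ with $0<z<1/2$, and suppose that
$y+t(\rho e_\phi,1)\in\Gamma$. If $t\le0$, then $|t|<1/2$ and
$1-\rho|t|<z-|t|$, which is impossible since $\rho\le2$. So $t>0$, and
\[
\sigma t^2+2(\rho\cos\phi-z)t+1-z^2<0 .
\]
This requires $\cos\phi<1/2$ and $1/7<t<5/\varepsilon$. The condition on $\phi$
holds on two thirds of the circle. Consequently,
\[
V_{K_1}(y)\le2U_\Gamma(y)\le\tfrac23\,7^s\log(35/\varepsilon)\le0.7\,T
\]
for small $\varepsilon$ and $s$. On the other hand, Lemma \ref{crude}(i) gives
$V_{K_1}(y)\le Cz/\varepsilon$, and $C\le0.7\,T$ for small $\varepsilon$.
\end{proof}

\section{Minimality of the cubic cone}\label{sec-proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first fix the kernel and then verify \eqref{one-sided}.

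\underline{\textsc{Part I}}. Fix $\kappa\in(0,1/100]$ with
$6C_0\kappa^{2/3}\le1/8$. We consider kernels
\[
K=K_1+MK_2+\eta K_3,\qquad M,\eta\in(0,1],
\]
all of which are admissible. On $S$, put
\[
q=\min\Big\{1,\frac z{\varepsilon r}\Big\}r^{-s},\qquad
R=MV_{K_2}+\eta V_{K_3}+2w_K+\frac{d}{8z^{1+s}}\1_Z .
\]
Note that $zr^{-1-s}\le q\le r^{-s}$. Parts (i) and (ii) of Lemma
\ref{decouple} give $w_{K_1}\preceq_\kappa q$. By Lemma \ref{decouple}(ii),
(iii) and Lemma \ref{crude}(i), all the other terms of $R$ are at most
$C_\kappa zr^{-1-s}$. Since $\kappa$ is now fixed, there is an absolute
constant $C_1$ such that
\begin{equation}\label{R}
R\le C_1q\quad\text{on }S.
\end{equation}

We choose the remaining parameters in the following order.
\begin{itemize}
\item[(1)] Put $N=C_1+2$. Fix $\varepsilon\le\varepsilon_0$ with
$\log(1/\varepsilon)\ge5C_1+6$.
\item[(2)] Fix $s_0\le\min\{s_1,s_2,1/4\}$ with
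$156\,s_0(\log(1/\varepsilon)+1)\le1/16$, and let $s<s_0$. Then
$T\ge5(C_1+1)$ and $156\,sT\le1/16$.
\item[(3)] Fix $\delta\le\delta_0$ with $\delta\xi_0\le\varepsilon$.
\item[(4)] Fix $\eta\in(0,1/100]$ with $\eta|b(K_3)|\le T/100$ and
$\eta C_s\le1/16$, where $C_s$ is the constant in Lemma \ref{crude}(ii).
\item[(5)] Put $M=(T-\eta\,b(K_3))/b(K_2)$.
\end{itemize}
By Proposition \ref{prop-K2}(a),
\begin{equation}\label{choices}
b(K)=0,\qquad \frac{6M}s\ge0.9\,T,\qquad M\le sT,\qquad m(K)\le3 .
\end{equation}

\underline{\textsc{Part II}}. Let $A\subset E$ be bounded, and split it as in
\eqref{split}. The excess of a disjoint union is the sum of the excesses, minus
twice the pairwise interactions. Since $b(K)=0$, \eqref{defC} and \eqref{id2}
give
\begin{equation}\label{master}
D_E(A)=\cC_K(A_1,A_2^\tau)+D_\Pi(A_3^\tau)-\int_{A_3^\tau}V_K
-2L_K(A_1\cup A_2^\tau,A_3^\tau)
\end{equation}
for every $\tau\in(2,3)$. By Propositions \ref{prop-K2}(b) and
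\ref{prop-K1}(b), Lemma \ref{crude}(ii), and the choices (2) and (4),
\[
\cC_K(A_1,A_2^\tau)\ge\tfrac38Q(A_1)+\big(N-\tfrac18\big)Q(A_2^\tau).
\]
Apply \eqref{half} to $K_1$ and $K_3$, and Proposition \ref{prop-K2}(c) to
$K_2$. With (3), \eqref{choices} and Proposition \ref{prop-K1}(c), we obtain
\[
D_\Pi(A_3^\tau)-\int_{A_3^\tau}V_{K_1}\ge(0.9-0.7)\,T\int_{A_3^\tau}q
\ge(C_1+1)\int_{A_3^\tau}q .
\]
Finally, Lemma \ref{decouple} and the choice of $\kappa$ give
\[
2\int_2^3L_K(A_1\cup A_2^\tau,A_3^\tau)\d\tau
\le\tfrac18Q(A\cap Z)+2\int_{A\cap S}w_K .
\]
We integrate \eqref{master} over $\tau\in(2,3)$ and insert these three bounds.
The potentials $V_{K_2}$ and $V_{K_3}$ are nonnegative on $S$, by the formula
in the proof of Lemma \ref{crude}(i). So the remaining losses on $A\cap S$ are
bounded by $R$, and \eqref{R} yields
\[
D_E(A)\ge\int_2^3\Big[\tfrac14Q(A_1)+\big(N-\tfrac14\big)Q(A_2^\tau)
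-C_1\int_{A_2^\tau\cap S}q+\int_{A_3^\tau}q\Big]\d\tau .
\]
On $A_2^\tau\cap S$ we have $d\ge z$, and hence $q\le dz^{-1-s}$. As $N=C_1+2$,
the expression in brackets is at least
\[
\frac14\int_{A_1\cup A_2^\tau}\frac{d}{|z|^{1+s}}\d x
+\int_{A_3^\tau}\frac z{r^{1+s}}\d x .
\]
Since $\dist(x,\partial E)\le\min\{d,|z|\}$ and $\max\{r,|z|\}\le|x|$, this
proves \eqref{one-sided}. Lemma \ref{reduction} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The case $n=2$ is the theorem of \cite{CSV} recalled in Section
\ref{sec-intro}, and the case $n=3$ is Theorem \ref{main}. Let $n\ge4$, and
take an even nonnegative function $\varphi\in C_c^\infty(\R^{n-3})$ of integral
$1$. For $(x,p)\in\R^3\times\R^{n-3}$, set
\[
\widetilde K(x,p)=\frac{K_1(x)+MK_2(x)}{|x|^{n-3}}\,
\varphi\Big(\frac p{|x|}\Big)+\frac{\eta\,c_{n,s}}{|(x,p)|^{n+s}}.
\]
We choose $c_{n,s}>0$ so that $\int\widetilde K(x,p)\d p=K(x)$. This kernel is
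admissible.

Let $\widetilde E=E\times\R^{n-3}$, and let $A\subset\widetilde E$ be bounded.
Put $A_x=\{p:(x,p)\in A\}$ and $f(x)=|A_x|$. Then
$L_{\widetilde K}(A,\widetilde E^c)=\int_EfU_{E^c}<\infty$. For every $p$ we
have $|A_x\setminus(A_y+p)|\ge(f(x)-f(y))_+$, and therefore
\[
L_{\widetilde K}(A,\widetilde E\setminus A)
\ge\int_E\int_E\big(f(x)-f(y)\big)_+K(x-y)\d y\d x .
\]
By the layer-cake formula and \eqref{one-sided}, the excess of $A$ in
$\widetilde E$ is at least $\int_0^\infty D_E(\{f>t\})\d t\ge0$. Since
$\widetilde E^c=-\widetilde E$, the argument of Lemma \ref{reduction} shows
that $\widetilde E$ minimizes $\Per_{\widetilde K}$.
\end{proof}

\appendix
\section{Appendix}\label{app}

Here $s\in(0,1)$ is arbitrary, and constants may depend on $s$ but not on
$\varepsilon$. We show that the stiffness of $K_1$ alone is enough for
stability.

\begin{proof}[Proof of Proposition \ref{prop-stable}]
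Let $F=\Gamma\cup\Gamma^-$. By symmetry, $F$ is stationary for $K\in\cK$
exactly when $h(K)=v(K)$.

\textsc{Step I}. We choose the kernel. By \eqref{chord} with $\lambda=0$, the
chords of $\Gamma$ for $K_1$ have length $2|1-\rho\cos\phi|/\sigma$. The angle
$\phi_1=\arccos(1/\rho)$ is comparable to $\sqrt\varepsilon$, and
$\phi_1|\phi-\phi_1|\preceq|1-\rho\cos\phi|$ on $[0,\pi]$. Hence
$0<h(K_1)\le C_s$, while $v(K_1)=0$.

Fix a nonzero $K_4\in\cK$ supported in $\{r\le|z|/2\}$. Then $h(K_4)=0$ and
$v(K_4)>0$. Choose $\eta\in(0,1]$ so small that
\[
M=\frac{h(K_1)+\eta\,(h(K_3)-v(K_3))}{v(K_4)}>0 .
\]
Then $M\le C_s$, the kernel $K=K_1+\eta K_3+MK_4$ is admissible, and $F$ is
stationary for it.

\textsc{Step II}. We bound the left-hand side of \eqref{stable}. The kernel
$K_1$ does not couple the two nappes. At $y=t(e_\phi,1)$, with $t>0$, the area
element is $\sqrt2\,t\d t\d\phi$, and
\[
|\nu(e)-\nu(y)|^2=1-\cos\phi,\qquad
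K_1(e-y)=\frac{|1-t|^{-3-s}}{2\pi\varepsilon}\,
\psi\Big(\frac{2t(1-\cos\phi)}{\varepsilon(1-t)^2}\Big).
\]
Where $K_1(e-y)\neq0$, we have $1-\cos\phi\le\varepsilon(1-t)^2/t$ and
$t\le C/\varepsilon$. Thus
\[
\int_\Sigma|\nu(e)-\nu(y)|^2K_1(e-y)
\preceq\int_0^{C/\varepsilon}\sqrt{\frac\varepsilon t}\,
\frac{\d t}{|1-t|^{s}}\le C_s .
\]
The corresponding integrals for $K_3$ and $K_4$ are finite constants. By
homogeneity, the left-hand side of \eqref{stable} is at most
$C_s\int_\Sigma f^2|z|^{-1-s}$.

\textsc{Step III}. We bound the right-hand side from below by the ground state
substitution, as in \cite{FS}. Let $\beta=(1-s)/2$. For $x,y$ on the same
nappe, with $t=z_y/z_x$,
\[
|f(x)-f(y)|^2\ge f(x)^2(1-t^{-\beta})+f(y)^2(1-t^{\beta}).
\]
Integrate this against $K_1$ over the pairs with $t\in[1/3,1/2]\cup[2,3]$. The
function $j(t)=\sqrt2\,t\int_{-\pi}^{\pi}K_1(e-t(e_\phi,1))\d\phi$ satisfies
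$j(1/t)=t^{1+s}j(t)$. So the right-hand side of \eqref{stable} is at least
\[
2\int_2^3(1-t^{-\beta})^2j(t)\d t\cdot\int_\Sigma f^2|z|^{-1-s}.
\]
The formula for $K_1(e-y)$ shows that $\varepsilon^{-1/2}\preceq j(t)$ on
$[2,3]$. Hence \eqref{stable} holds once $\varepsilon$ is small enough.
\end{proof}

\end{document}
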